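# Eigenvalues of open manifolds of nonnegative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle, in every dimension, the question whether the Laplacian of a complete noncompact manifold of nonnegative sectional curvature has purely continuous spectrum. In dimension two it always does, and there is not even an eigenfunction in $L^4$. In every dimension $n\ge3$ there is a complete, strictly convex hypersurface of $\mathbb R^{n+1}$, with bounded geometry, that has infinitely many embedded eigenvalues.

## 1. Introduction

Manifolds are smooth, connected and without boundary. *Open* means complete and noncompact. We write $\Delta=\operatorname{div}\nabla$. An *eigenvalue* is a number $\lambda$ for which $\Delta u+\lambda u=0$ has a nonzero solution in $L^2$.

If $M$ is open and $\mathrm{Ric}\ge0$, the spectrum of $-\Delta$ is $[0,\infty)$, by work of J. Wang [Wa] and Lu–Zhou [LZ]. This says nothing about its type. The following question, usually attributed to Yau (see [Y2]), was studied by Escobar [E], Escobar–Freire [EF] and Donnelly; see the survey [D3].

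> **Question.** Does every open manifold of nonnegative, or of positive, sectional curvature have purely continuous spectrum, that is, no eigenvalues?

### Previous results

Absence of eigenvalues was known under symmetry assumptions or quantitative control of the geometry at infinity.

* Tayoshi [T] and Escobar [E] treated rotationally symmetric metrics.
* Karp [Ka], Donnelly–Garofalo [DG] and Escobar–Freire [EF] treated manifolds with a pole under further conditions on the curvature, such as decay.
* Donnelly [D2], Kumura [Ku] and Ito–Skibsted [IS] treated expanding ends carrying a distance-like function with controlled Hessian.

In the other direction, Donnelly [D1] and Jitomirskaya–Liu [JL] constructed asymptotically flat manifolds with eigenvalues, but these are not nonnegatively curved. Under the weaker hypothesis $\mathrm{Ric}\ge0$ there are both positive and negative results, reviewed in [D4]. That hypothesis allows a circle fibre to shrink to zero at infinity, which confines the nonzero Fourier modes.

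To my knowledge, the Question was open in every dimension $n\ge2$.

### New results

The answer is yes for $n=2$ and no for every $n\ge3$.

**Theorem A.** *Let $M$ be an open surface with Gauss curvature $K\ge0$. Then $M$ has no eigenvalues. Moreover, if $\lambda>0$, $1\le p\le4$ and $u\in L^p(M)$ satisfies $\Delta u+\lambda u=0$, then $u=0$.*

No pole, symmetry, curvature decay or upper curvature bound is assumed. The exponent $4$ is sharp, since the Bessel function $J_0(|x|)$ lies in $L^p(\mathbb R^2)$ for every $p>4$.

For the second theorem, write $x=(x_1,x')\in\mathbb R\times\mathbb R^{n-1}$ and put
$$\rho(x)=1-\frac{x_1^2}{4}-|x'|^2,\qquad \Omega=\{\rho>0\}.$$

**Theorem B.** *Let $n\ge3$. For every sufficiently large $a$ and every $b\ge b_0(a,n)$, the graph $M^n\subset\mathbb R^{n+1}$ of*
$$\Phi(x)=\frac{1}{(1+ax_1^2)\,\rho(x)}+b|x|^2,\qquad x\in\Omega,$$
*has the following properties.*

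1. *$M$ is complete, real analytic and diffeomorphic to $\mathbb R^n$. Its second fundamental form is positive definite, so its sectional curvature and its curvature operator are positive.*
2. *$M$ has bounded curvature and positive injectivity radius.*
3. *$M$ has infinitely many distinct positive eigenvalues. They are embedded in the essential spectrum $[0,\infty)$.*

### Method

Theorem B shares tools with the work of Bessa, Montenegro and Piccione [BMP] on Riemannian submersions with compact fibres. They estimate fundamental tones outside compact sets by lifting functions and integrating along fibres. They then locate the essential spectrum with the decomposition principle of Donnelly–Li [DL]. They find that minimal fibres preserve the bottom of the essential spectrum, whereas the mean curvature of the fibres can create discrete spectrum that the base does not have.

In nonnegative curvature the full Laplacian has no discrete spectrum, so we apply the decomposition principle inside one symmetry class. Our hypersurface is asymptotic to a cylinder over an ellipsoid, and its cross-sections are slightly narrowed at the waist. The narrowing is compatible with convexity, and it lowers the energy of odd functions.

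Theorem A shows that no such effect exists on a surface. As in [BMP], we take the divergence of a vector field built from an eigenfunction, but here the field is quartic. It involves the classical $P$-function $|\nabla u|^2+\lambda u^2$ (see [S]) and gives
$$\|\nabla u\|_4\le\sqrt\lambda\,\|u\|_4$$
with an explicit deficit. We prove the reverse inequality by a Rellich–Pohozaev identity whose multiplier depends on $u^2$, in the spirit of the interaction Morawetz estimates of [CKSTT]. The deficit must then vanish.

## 2. Surfaces: proof of Theorem A

We use Bochner's formula, Bishop–Gromov comparison and three published facts.

* **(F1)** An open manifold with $\mathrm{Ric}\ge0$ has infinite volume (Calabi, Yau). An $L^2$ harmonic function on a complete manifold is constant. See [Y1] for both.
* **(F2)** On a complete $m$-manifold with $\mathrm{Ric}\ge0$, every nonnegative subharmonic function $h$ satisfies $h(z)\le C(m)\operatorname{vol}(B(z,1))^{-1}\int_{B(z,1)}h$ (Li–Schoen [LS]).
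* **(F3)** An open surface with $K\ge0$ satisfies $\inf_x\operatorname{area}B(x,1)>0$ (Croke–Karcher [CK, Theorem A]; see also [AP]).

By (F1), $0$ is not an eigenvalue. Let $\lambda>0$, and let $u\in L^p$, $1\le p\le4$, solve $\Delta u=-\lambda u$. Then $u$ is smooth, and we may take it real.

The function $u(x)e^{\sqrt\lambda s}$ is harmonic on $M\times\mathbb R$, so the $p$-th power of its absolute value is subharmonic. By (F3) and Bishop–Gromov, the unit balls of $M\times\mathbb R$ have volume bounded below. Hence (F2), applied at $(x,0)$, shows that $u$ is bounded. Therefore
$$u\in L^4(M).$$

Put
$$w=|\nabla u|^2,\qquad P=w+\lambda u^2,\qquad U=\operatorname{Hess}u.$$
Tensor norms are Hilbert–Schmidt norms. Bochner's formula reads
$$\Delta w=2|U|^2-2\lambda w+2Kw.\tag{2.1}$$
Fix $o\in M$ and let $\eta_k=\min\{1,(2-d(o,\cdot)/k)_+\}$ for $k\ge1$. These Lipschitz functions have compact support, increase to $1$, and satisfy $|\nabla\eta_k|\le1/k$.

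### 2.1. Integrability

**Lemma 2.1.** *The functions $w$, $|\nabla w|$, $P$ and $|\nabla P|$ belong to $L^2(M)$.*

*Proof.* Write $\eta=\eta_k$ and set
$$A=\int\eta^4w^2,\qquad D=\Big(\int\eta^6|\nabla w|^2\Big)^{1/2},\qquad N=\|u\|_4.$$
By (2.1), $\Delta w\ge-2\lambda w$. Multiplying by $\eta^6w$ and integrating by parts gives
$$D^2\le2\lambda A+6\int\eta^5w|\nabla w|\le2\lambda A+6A^{1/2}D.$$
Hence $D^2\le(4\lambda+36)A$.

Next, integrate by parts in $A=\int\eta^4w\langle\nabla u,\nabla u\rangle$ and apply Hölder's inequality:
$$\begin{aligned}
A&=\lambda\int\eta^4wu^2-\int\eta^4u\langle\nabla u,\nabla w\rangle-4\int\eta^3uw\langle\nabla u,\nabla\eta\rangle\\
&\le\lambda N^2A^{1/2}+NA^{1/4}D+4NA^{3/4}.
\end{aligned}$$
Together, these inequalities give $A+D^2\le C(\lambda)N^4$. Letting $k\to\infty$ shows that $w$ and $|\nabla w|$ lie in $L^2$. The claims about $P$ follow, because $\nabla P=\nabla w+2\lambda u\nabla u$ and $u,|\nabla u|\in L^4$. ∎

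### 2.2. An upper bound for the gradient

**Lemma 2.2.** *We have*
$$\int|\nabla P|^2+\int Kw^2=2\lambda\Big(\lambda^2\int u^4-\int w^2\Big).\tag{2.2}$$

*Proof.* Regard $U$ as a symmetric endomorphism. Since $\operatorname{tr}U=-\lambda u$,
$$\nabla w=2U\nabla u,\qquad \nabla P=2\big(U-(\operatorname{tr}U)I\big)\nabla u.$$
In dimension two, the Cayley–Hamilton theorem says that $U^2-(\operatorname{tr}U)U=-(\det U)I$. Thus
$$\langle\nabla w,\nabla P\rangle=-4w\det U.$$
From (2.1) and $\Delta(u^2)=2w-2\lambda u^2$ we get
$$\Delta P=2|U|^2-2(\operatorname{tr}U)^2+2Kw=-4\det U+2Kw.$$
Consequently $w\Delta P=\langle\nabla w,\nabla P\rangle+2Kw^2$ everywhere. Substituting $\nabla w=\nabla P-2\lambda u\nabla u$, we find
$$\operatorname{div}(w\nabla P)=2|\nabla P|^2-4\lambda u\langle\nabla u,\nabla P\rangle+2Kw^2.$$
Also, since $P(w-\lambda u^2)=w^2-\lambda^2u^4$,
$$\operatorname{div}(Pu\nabla u)=u\langle\nabla u,\nabla P\rangle+w^2-\lambda^2u^4.$$
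The vector field $Z=\tfrac12w\nabla P+2\lambda Pu\nabla u$ therefore satisfies
$$\operatorname{div}Z=|\nabla P|^2+Kw^2+2\lambda(w^2-\lambda^2u^4).$$

By Lemma 2.1, $|Z|\in L^1$, so
$$\Big|\int\eta_k\operatorname{div}Z\Big|\le\frac{\|Z\|_1}{k}\longrightarrow0.$$
Monotone convergence for the term $Kw^2$, and dominated convergence for the others, give (2.2). ∎

### 2.3. The reverse inequality

**Lemma 2.3.** *We have $\lambda^2\int u^4\le\int w^2$.*

*Proof.* Consider the symmetric tensor
$$Q=du\otimes du-\tfrac12wg.$$
In dimension two it is trace free and $|Q|^2=w^2/2$. Its divergence is
$$\operatorname{div}Q=(\Delta u)\,du+U(\nabla u,\cdot)-\tfrac12dw=-\tfrac\lambda2\,d(u^2).$$

Let $f\in C_c^\infty(M)$, and let $\operatorname{Hess}_0f=\operatorname{Hess}f-\frac12(\Delta f)g$. Two integrations by parts give
$$\int\langle Q,\operatorname{Hess}_0f\rangle=\int\langle Q,\operatorname{Hess}f\rangle=-\frac\lambda2\int u^2\Delta f.$$
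The integrated Bochner formula gives
$$\int|\operatorname{Hess}_0f|^2=\frac12\int(\Delta f)^2-\int K|\nabla f|^2\le\frac12\int(\Delta f)^2.$$
By the Cauchy–Schwarz inequality,
$$\lambda\Big|\int u^2\Delta f\Big|\le\|w\|_2\,\|\Delta f\|_2\qquad\text{for all }f\in C_c^\infty(M).\tag{2.3}$$

The space $\Delta C_c^\infty(M)$ is dense in $L^2(M)$. Indeed, a function orthogonal to it is an $L^2$ harmonic function, and so vanishes by (F1). Choose $f_j\in C_c^\infty(M)$ with $\Delta f_j\to u^2$ in $L^2$. In the limit, (2.3) becomes $\lambda\|u^2\|_2^2\le\|w\|_2\|u^2\|_2$, which is the claim. ∎

### 2.4. Conclusion

By Lemma 2.3, the right side of (2.2) is nonpositive. Since $K\ge0$, it follows that $\nabla P=0$. Thus $P$ is a constant belonging to $L^2(M)$. The area of $M$ is infinite, so $P=0$, and hence $u=0$. This proves Theorem A. ∎

## 3. Higher dimensions: proof of Theorem B

Let $n\ge3$ and $a,b>0$, and put
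$$W=(1+ax_1^2)^{-1},\qquad \Sigma=\partial\Omega.$$
Then $\Phi=W/\rho+b|x|^2$. Denote by $g$ the induced metric on the graph $M$, and by $t=x_{n+1}$ its height function.

Since $\Phi\to\infty$ at $\Sigma$, the graph is a closed submanifold of $\mathbb R^{n+1}$ and $t$ is proper. In particular $M$ is complete. It is real analytic and diffeomorphic to $\Omega$, hence to $\mathbb R^n$.

### 3.1. Convexity

**Lemma 3.1.** *For each $a>0$ there is $b_0>0$ such that the Euclidean Hessian $D^2\Phi$ is positive definite on $\Omega$ whenever $b\ge b_0$.*

*Proof.* Let $\psi_0=(1+ax_1^2)\rho$. On $\Omega$,
$$D^2(1/\psi_0)=\psi_0^{-2}\Big(-D^2\psi_0+\frac2{\psi_0}\,d\psi_0\otimes d\psi_0\Big).\tag{3.1}$$
At a point of $\Sigma$, the restriction of $-D^2\psi_0$ to $\ker d\psi_0=T\Sigma$ equals that of $-(1+ax_1^2)D^2\rho$, which is positive definite.

Therefore $d\psi_0(\xi)^2$ is bounded away from zero on the compact set of unit vectors $\xi$, based on $\Sigma$, for which $-D^2\psi_0(\xi,\xi)\le0$. So for some $C$ the form $-D^2\psi_0+C\,d\psi_0\otimes d\psi_0$ is positive definite along $\Sigma$, and hence near $\Sigma$.

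Close enough to $\Sigma$ we also have $2/\psi_0\ge C$. Thus (3.1) is positive definite outside a compact subset of $\Omega$. On that compact subset it is bounded below, and adding $2bI$ with $b$ large makes it positive definite. ∎

The second fundamental form of $M$ is $D^2\Phi/\sqrt{1+|D\Phi|^2}$. Lemma 3.1 and the Gauss equation now prove assertion 1.

### 3.2. The end

Let $\gamma$ be the induced metric of $\Sigma$ and $\nu$ its outward unit normal. Let $\mathrm{II}=\langle d\nu(\cdot),\cdot\rangle$ and $H=\operatorname{tr}_\gamma\mathrm{II}$.

The function
$$\psi=\frac1\Phi=\frac{\rho}{W+b|x|^2\rho}$$
extends smoothly across $\Sigma$. It vanishes there, and its inward normal derivative is $|D\rho|/W>0$. By the implicit function theorem, for small $s\ge0$ the level set $\{\psi=s\}\subset\overline\Omega$ is parametrized by
$$X_s(y)=y-r(y,s)\nu(y),\qquad y\in\Sigma.$$
Here $r$ is smooth up to $s=0$, and
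$$r(y,0)=0,\qquad \partial_sr(y,0)=v(y):=\frac{W(y)}{|D\rho(y)|}.$$
Note that $v$ does not depend on $b$. The metrics $\gamma_s$ induced on $\Sigma$ by $X_s$ depend smoothly on $s$ and satisfy
$$\gamma_s=\gamma-2sv\,\mathrm{II}+O(s^2).\tag{3.2}$$

For large $t_0$, the end $\{t>t_0\}$ of $M$ is parametrized by
$$F:\Sigma\times(t_0,\infty)\to M,\qquad F(y,t)=(X_{1/t}(y),t).$$
Since $\partial_tF=(O(t^{-2}),1)$, in these coordinates
$$(1-Ct^{-2})\,\hat g\le g\le(1+Ct^{-2})\,\hat g,\qquad \hat g:=dt^2+\gamma_{1/t}.\tag{3.3}$$
For $\hat g$, the height function is a Riemannian submersion with compact fibres $(\Sigma,\gamma_{1/t})$.

Because $r$ is smooth up to $s=0$, the metric $g$ converges with all derivatives to $dt^2+\gamma$ as $t\to\infty$. The complement of the end is compact, so assertion 2 follows.

### 3.3. A symmetry class

The group $G=\{\pm1\}\times O(n-1)$ acts isometrically on $M$ and $\Sigma$, through its action on $(x_1,x')$. The map $F$ is equivariant.

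Call a function on $M$ or $\Sigma$ *admissible* if it is $O(n-1)$-invariant and odd in $x_1$. The orthogonal projection onto the admissible $L^2$ functions is a signed average over $G$, so it commutes with the Laplacian. Let $L$ be the self-adjoint restriction of $-\Delta_M$ to the admissible $L^2$ functions. Every eigenvalue of $L$ is an eigenvalue of $M$.

Let $\mu$ be the lowest eigenvalue of $-\Delta_\Sigma$ on admissible functions, and let $\varphi$ be a corresponding real eigenfunction. An odd constant is zero, so $\mu>0$. Neither $\mu$ nor $\varphi$ depends on $a$ or $b$.

The next lemma is an equivariant form of the argument by fibre integration and the decomposition principle in [BMP].

**Lemma 3.2.** *The essential spectrum of $L$ is contained in $[\mu,\infty)$.*

*Proof.* Let $T$ be large, and let $f\in H^1(M)$ be admissible and supported in $\{t\ge T\}$. For almost every $t$, the function $f(\cdot,t)$ is admissible on $\Sigma$, so
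$$\int_\Sigma|d_yf|_\gamma^2\,dV_\gamma\ge\mu\int_\Sigma f^2\,dV_\gamma.$$
Integrating in $t$ and using (3.2) and (3.3), we obtain
$$\int_M|\nabla f|^2\ge(1-C/T)\,\mu\int_Mf^2.\tag{3.4}$$

Let $\lambda\in\sigma_{\rm ess}(L)$. Choose a Weyl sequence $f_j$ in the domain of $L$: thus $\|f_j\|_2=1$, $f_j\rightharpoonup0$ and $\|(L-\lambda)f_j\|_2\to0$. Then $\int|\nabla f_j|^2\to\lambda$. By Rellich's compactness theorem, $f_j\to0$ in $L^2$ on compact sets.

Choose smooth functions $\alpha,\beta$ of $t$ with $\alpha^2+\beta^2=1$, such that $\beta=0$ for $t\le T$ and $\beta=1$ for $t\ge T+1$. Then
$$\int|\nabla f_j|^2=\int|\nabla(\alpha f_j)|^2+\int|\nabla(\beta f_j)|^2-\int(|\nabla\alpha|^2+|\nabla\beta|^2)f_j^2.$$
The last integral tends to $0$, and $\|\beta f_j\|_2\to1$. Applying (3.4) to $\beta f_j$ gives $\lambda\ge(1-C/T)\mu$. Now let $T\to\infty$. ∎

### 3.4. Narrowing the waist lowers the energy

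For small $s\ge0$, define
$$E(s)=\int_\Sigma\big(|d\varphi|^2_{\gamma_s}-\mu\varphi^2\big)\,dV_{\gamma_s}.$$
This function is smooth and $E(0)=0$.

**Lemma 3.3.** *The derivative $E'(0)$ does not depend on $b$, and it is negative for all sufficiently large $a$.*

*Proof.* By (3.2), at $s=0$ we have
$$\partial_s|d\varphi|^2_{\gamma_s}=2v\,\mathrm{II}(\nabla\varphi,\nabla\varphi),\qquad \partial_s\,dV_{\gamma_s}=-vH\,dV_\gamma.$$
Hence
$$E'(0)=\int_\Sigma\frac{W}{|D\rho|}\,S\,dV_\gamma,\qquad S:=2\,\mathrm{II}(\nabla\varphi,\nabla\varphi)-H\big(|\nabla\varphi|^2-\mu\varphi^2\big).\tag{3.5}$$
This does not involve $b$.

Let $\ell\in[-\ell_0,\ell_0]$ be signed arclength along the meridians of $\Sigma$, measured from the equator $\{x_1=0\}$. With $R=|x'|$,
$$\gamma=d\ell^2+R(\ell)^2g_{S^{n-2}}.$$
The function $\varphi$ depends only on $\ell$. On $(-\ell_0,\ell_0)$ it satisfies
$$\varphi''+(n-2)\frac{R'}R\varphi'+\mu\varphi=0,\qquad\varphi(0)=0.$$
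Since $\varphi\not\equiv0$, uniqueness for this equation gives $\varphi'(0)\ne0$.

The meridian is the curve $R=\sqrt{1-x_1^2/4}$. At the equator, its principal curvature is $1/4$, and the other $n-2$ principal curvatures equal $1$. The gradient of $\varphi$ points along the meridian. Therefore
$$S(0)=\Big(\frac12-\Big(n-2+\frac14\Big)\Big)\varphi'(0)^2=\Big(\frac94-n\Big)\varphi'(0)^2<0.\tag{3.6}$$
This is where $n\ge3$ is used.

We can write (3.5) as
$$E'(0)=\int_{-\ell_0}^{\ell_0}\frac{B(\ell)}{1+ax_1(\ell)^2}\,d\ell,\qquad B=\operatorname{vol}(S^{n-2})\,\frac{R^{n-2}S}{|D\rho|}.$$
The function $B$ is continuous and independent of $a$. By (3.6), there are $\delta,\kappa>0$ with $B\le-\kappa$ on $[-\delta,\delta]$.

Let $a\ge\delta^{-2}$. Since $|x_1(\ell)|\le|\ell|$, the denominator is at most $2$ for $|\ell|\le a^{-1/2}$. For $|\ell|\ge\delta$, the function $|x_1(\ell)|$ is bounded below by a positive constant. Thus
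$$E'(0)\le-\kappa a^{-1/2}+Ca^{-1},$$
with $C$ independent of $a$. This is negative for large $a$. ∎

### 3.5. Infinitely many eigenvalues

Fix $a$ as in Lemma 3.3, and then $b$ as in Lemma 3.1. From now on constants may depend on both. We have
$$E(s)=-cs+O(s^2),\qquad c>0.$$

Choose $\chi\in C_c^\infty((1,2))$ with $\int\chi^2=1$. For large $T$, define
$$f_T(y,t)=\chi(t/T)\,\varphi(y)$$
on the end, and extend it by zero. This is a smooth, compactly supported, admissible function. We evaluate on it the quadratic form
$$q(f)=\int_M\big(|\nabla f|^2-\mu f^2\big)\,dV_g.$$

The support of $f_T$ has volume $O(T)$, and $f_T$ and $|df_T|$ are bounded uniformly in $T$. By (3.3), replacing $g$ by $\hat g$ changes $q(f_T)$ by $O(T^{-2}\cdot T)=O(T^{-1})$. Since $\partial_tf_T=O(T^{-1})$, the term $(\partial_tf_T)^2$ also contributes $O(T^{-1})$. Integration along the fibres gives
$$\begin{aligned}
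q(f_T)&=\int_T^{2T}\chi(t/T)^2E(1/t)\,dt+O(T^{-1})\\
&=-c\int_1^2\frac{\chi(\tau)^2}{\tau}\,d\tau+O(T^{-1})\\
&\le-\frac c2+O(T^{-1}).
\end{aligned}$$
So there is $T_1$ such that $q(f_T)<0$ for all $T\ge T_1$.

The functions $f_{2^jT_1}$, $j\ge0$, have disjoint supports. Hence $q$ is negative definite on their infinite-dimensional span. It follows that the spectral projection of $L$ for $[0,\mu)$ has infinite rank. Otherwise some nonzero $f$ in this span would be orthogonal to its range, and the spectral theorem would give $q(f)\ge0$.

By Lemma 3.2, the spectrum of $L$ in $[0,\mu)$ consists of isolated eigenvalues of finite multiplicity, which can accumulate only at $\mu$. By (F1), $0$ is not among them. Thus $M$ has eigenvalues
$$0<\lambda_1<\lambda_2<\cdots,\qquad\lambda_j\to\mu.$$
Since $\mathrm{Ric}>0$, the essential spectrum of the full Laplacian is $[0,\infty)$ by [Wa, LZ], so all these eigenvalues are embedded. This proves assertion 3 and completes the proof of Theorem B. ∎

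## 4. Remarks

**The role of the fibres.** Away from $\{x'=0\}$, the map $(x_1,x',t)\mapsto(x_1,|x'|,t)$ is a Riemannian submersion from $M$ onto a surface $N$. Its fibres are round $(n-2)$-spheres of radius $R=|x'|$. Our eigenfunctions are lifts of functions on $N$. On such lifts, $\Delta_M$ acts as
$$\Delta_N+(n-2)\langle\nabla\log R,\nabla\,\cdot\,\rangle,$$
where the drift is minus the mean curvature vector of the fibres. The base $N$ is half of the complete convex surface given by the same formula $\Phi$ with $n=2$. That surface has no eigenvalues, by Theorem A. So the eigenvalues of $M$ are created by the mean curvature of the fibres, as in [BMP].

**What is not claimed.** Theorem A does not exclude singular continuous spectrum. The examples of Theorem B have linear volume growth, and we do not decide whether eigenvalues can occur for $n\ge3$ under the extra assumption of Euclidean volume growth.
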